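\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\p}{\partial}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title{Current distribution in a driven diffusive system\\ at its critical dimension: exact asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the singularity of the current large deviation function of the two-dimensional noisy Burgers equation on a periodic $L\times L$ lattice, at arbitrary fixed drive. On the side of enhanced currents, we prove that the nonlinear part of the dynamical free energy per site is asymptotic to $\cA\,s^2[\ln\min(L^2,1/|s|)]^{2/3}$, uniformly in $L$ and in the counting parameter $s$. The amplitude $\cA$ is explicit, and depends neither on the discretisation nor on the bare longitudinal diffusivity. This establishes a renormalisation group prediction of Lecomte, T\"auber, and van Wijland, and supplements it with its amplitude, its finite-size crossover, and an error bound.
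\end{abstract}

\section{Introduction}

\subsection{Motivations}

The probability that a large system sustains an atypical current is well understood in two situations. Macroscopic fluctuation theory applies when the drive vanishes with the inverse system size \cite{bd1,bertini}. At fixed drive, the Bethe ansatz solves certain one-dimensional models, whose dynamical free energy $\mu(s)$ has an $|s|^{5/3}$ singularity \cite{dl,da}. Neither method reaches a two-dimensional system at fixed drive. For that case Lecomte, T\"auber, and van Wijland \cite{ltw} combined a Gaussian determinant with the renormalisation group (RG) flow of \cite{js}, and predicted
\begin{equation}\label{pred}
L^{-2}\mu(s)\simeq -j_0s+\cA_2\,s^2(-\ln|s|)^{2/3}\qquad (L\to\infty,\ s\to0^-).
\end{equation}
They left the amplitude $\cA_2$ undetermined.

Much has since been learned about \emph{typical} fluctuations in two dimensions. Mode coupling theory predicts a diffusivity growing as $(\ln t)^{2/3}$ \cite{bks,krug}. This was proved up to diverging corrections by Yau for the exclusion process \cite{yau}, following \cite{lqsy}, and by De Gaspari and Haunschmid-Sibitz for the Burgers equation \cite{dghs}. Cannizzaro, Moulard, and Toninelli obtained the sharp constant and a Gaussian scaling limit for the Burgers equation \cite{cmt}. Their work has been extended to other nonlinearities \cite{ckm} and to the exclusion process \cite{moulard}.

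These theorems do not give \eqref{pred}. The function $\mu(s)$ is governed by histories of probability $\ee^{-O(L^2t)}$, with $t$ and $L$ sent to infinity before $s\to0$. The perturbation of the generator is then extensive, while the relaxation rates of the long waves vanish. To our knowledge, \eqref{pred} has not been proved for any model. The purpose of this work is to prove a sharper form of it for the Langevin equation studied in \cite{ltw}.

The model and the results are presented in the next two subsections. In section 2 we construct an approximate solution of the Poisson equation for the current. Its first step, section \ref{loops}, is a lattice version of the resolvent ansatz of \cite{cgt,cmt}, which descends from \cite{lqsy,yau}. The new part is the passage from this mean-square information to large deviations, completed in sections 3 and 4. It borrows the decomposition into Neumann boxes from the dilute Bose gas \cite{ly} and from non-gradient hydrodynamics \cite{kl}. The separate use of even and odd trial functions follows the variational principles for convection and diffusion \cite{fp}. Section 5 draws the consequences for the current distribution, and section 6 concludes.

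\subsection{Presentation of the model}

The density fluctuation $\phi_x\in\mathbb R$ lives on the $L\times L$ discrete torus, with $\sum_x\phi_x=0$. The drive points along $\be_1$, and $\nabla_i\phi_x=\phi_{x+\be_i}-\phi_x$. The dynamics is $\p_t\phi_x=\sum_i[j_i(x-\be_i)-j_i(x)]$, with
\begin{equation}\label{model}
j_1=j_0-D\lambda\nabla_1\phi-\frac{Dg}{2}\,w(\phi)+\eta_1,\qquad j_2=-D\nabla_2\phi+\eta_2 .
\end{equation}
Here $D,\lambda,g>0$, and the $\eta_i(x,t)$ are independent white noises of strengths $2D\lambda$ and $2D$. The $w_x$ are the translates of a quadratic form in finitely many variables, which discretises $\phi^2$. We only require that
\begin{equation}\label{hyp}
w_x(\phi\equiv1)=1,\qquad \sum_x w_x(\phi)\,\nabla_1\phi_x=0\quad\text{for all }\phi .
\end{equation}
The standard example \cite{ss} is
\begin{equation}\label{example}
w_x=\tfrac13\big(\phi_x^2+\phi_x\phi_{x+\be_1}+\phi_{x+\be_1}^2\big).
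\end{equation}
This is the first model of \cite{ltw} with $\sigma=\lambda$ in their notation, which is the case in which \eqref{pred} was derived.

Let $\nu$ be the product of standard Gaussian measures, and $\nu_L$ its version on the torus conditioned on $\sum_x\phi_x=0$. By \eqref{hyp} the nonlinearity conserves $\sum_x\phi_x^2$, so the process does not explode. The measure $\nu_L$ is stationary (section \ref{operator}), and we start from it. The stationary mean of $j_1$ is denoted by $\bar\jmath$.

\subsection{Large deviation functions}

Let $Q(t)=\int_0^t\dd t'\sum_xj_1(x,t')$ and
\[
\mu(s)=\lim_{t\to\infty}\frac1t\ln\big\langle\ee^{-sQ(t)}\big\rangle .
\]
Statements on a limit $t\to\infty$ are understood to hold for both the upper and the lower limit.

\begin{theorem}\label{main}
Fix $D,\lambda,g,w$ and $0<\alpha<1/6$. There are constants $C,\ell_0$ such that, whenever $s<0$ and $\ell=\ln\min(L^2,1/|s|)\ge\ell_0$,
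\begin{equation}\label{result}
\Big|L^{-2}\mu(s)+\bar\jmath\,s-\cA\,s^2\ell^{2/3}\Big|\le C s^2\ell^{2/3-\alpha},
\qquad \cA=D\Big(\frac{3g^2}{32\pi}\Big)^{2/3}.
\end{equation}
\end{theorem}

No relation between $s$ and $L$ is assumed, and $g$ need not be small. For $L\to\infty$ we obtain \eqref{pred}, with the mean current $\bar\jmath$ in the linear term and $\cA_2=\cA$. For $|s|\le L^{-2}$ the coefficient of $s^2$ saturates at $\cA(2\ln L)^{2/3}$. The value of $\cA$ coincides with the amplitude of the diffusivity in \cite{krug,cmt}, and with what one finds by integrating the one-loop flow.

\begin{corollary}\label{cor}
Let $q>0$ and $\ell_q=\ln\min(L^2,1/q)$. As $\ell_q\to\infty$,
\[
\lim_{t\to\infty}\frac1{L^2t}\ln\mathrm{Prob}\big[Q(t)\ge(\bar\jmath+q)L^2t\big]=-\frac{q^2}{4\cA\,\ell_q^{2/3}}\,\big(1+o(1)\big).
\]
\end{corollary}

The restriction to $s<0$ is necessary, as we show in section 5.

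\section{Renormalisation}

\subsection{Operator formulation}\label{operator}

We set $D=1$ by rescaling time. The noise $\sum_x\eta_1(x)$ is independent of the divergence of the noise, hence of $\phi$. Therefore
\begin{equation}\label{reduce}
\mu(s)=L^2(-\bar\jmath s+\lambda s^2)+E,\qquad
E=\lim_{t\to\infty}\frac1t\ln\Big\langle\ee^{-\gamma\int_0^t\cW\,\dd t'}\Big\rangle,
\end{equation}
where $\gamma=-sg/2>0$ and $\cW=\sum_x[w_x-\nu_L(w_x)]$.

Write $\p_x=\p/\p\phi_x$ and $\p F=(\p_xF)_x$. For a bond $b=(x,i)$ put $\p_b=\p_{x+\be_i}-\p_x$. Its adjoint is $\p_b^*=-\p_b+\nabla_i\phi_x$. Let $\lambda_b=\lambda$ for $i=1$ and $\lambda_b=1$ for $i=2$. The generator is $\cL=S+A$, where
\[
S=-\sum_b\lambda_b\p_b^*\p_b,\qquad AF=v(\phi,\phi;\p F),\qquad
v(\varphi,\varphi';h)=-\frac g2\sum_xw_x(\varphi,\varphi')\nabla_1h_x ,
\]
and $w_x(\cdot,\cdot)$ is the symmetric bilinear form of $w_x$. Polarising \eqref{hyp} gives
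\begin{equation}\label{cyclic}
v(\varphi,\varphi;h)=-2v(\varphi,h;\varphi).
\end{equation}
The vector field $A$ has divergence $2\sum_xv(\phi,\delta_x;\delta_x)=-\sum_xv(\delta_x,\delta_x;\phi)$, which vanishes by translation invariance. Since $A$ conserves $\sum\phi_x$ and $\sum\phi_x^2$, it is antisymmetric for $\nu$ and for $\nu_L$.

We write $\Gamma(F)=\sum_b\lambda_b(\p_bF)^2$ and $\cE(F)=\nu(\Gamma(F))$. A subscript $B$ restricts the sum to the bonds inside $B$. Unless indicated otherwise, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\nu)$. A \emph{flow} is a family of functions $J=(J_b)$, and
\[
\p^*J=\sum_b\p_b^*J_b,\qquad |J|^2=\sum_bJ_b^2/\lambda_b .
\]
The flow equal to $1$ on longitudinal bonds and to $0$ on transverse ones is also denoted by $\be_1$.

For a square $B$ of side $R$, let $m_B=R^{-1}\sum_{x\in B}\phi_x$ and $\phi^\perp=\phi-m_B/R$. Let $\nu^m$ be the law of the field in $B$ given $m_B=m$. If $Y$ is a function of this field with $\nu^m(Y)=0$ for all $m$, we put
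\[
\|Y\|_{-1,B}=\sup_h\,\langle Y,h\rangle/\cE_B(h)^{1/2}.
\]
By duality, this is the least norm of a flow in $B$ with $\p^*J=Y$.

We shall use three facts. The first two follow from the Gaussian Poincar\'e and logarithmic Sobolev inequalities \cite{bgl}, since the Neumann Laplacian of $B$ has a gap of order $R^{-2}$.
\begin{itemize}
\item[(F1)] If $\nu^m(\psi)=0$, then $\nu^m(\psi^2)\le CR^2\nu^m(\Gamma_B(\psi))$.
\item[(F2)] Let $H(\phi^\perp)\ge0$ have mean and Euclidean Lipschitz constant at most $a$. Then $\nu^m(H^2\psi^2)\le Ca^2\nu^m(\psi^2+R^2\Gamma_B(\psi))$. Indeed $\nu^m(\ee^{H^2/Ca^2})\le2$, and the entropy inequality applies.
\item[(F3)] If $F$ depends only on sites of $B$ beyond a fixed distance from its boundary, then $\nu^m(SF)=\nu^m(AF)=0$. Indeed, $B$ may be closed into a torus without changing $SF$ or $AF$.
\end{itemize}

\subsection{Choice of scales}

Fix $\beta\in(1/2,1)$ with $\alpha<(1-\beta)/3$, and define
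\[
c_0=\frac{3g^2}{32\pi},\quad G=\frac4{g^2}(c_0\ell)^{2/3},\quad N=\lceil\ln^2\ell\rceil,\quad K=\ee^{N^2},\quad \delta=N^7\ell^{-(1-\beta)/3}.
\]
By \eqref{reduce}, Theorem \ref{main} follows from
\begin{equation}\label{goal}
E=\gamma^2L^2G\,\big(1+O(\delta)\big).
\end{equation}
Let $r$ be the multiple of $8$ closest to $\ee^{\ell/2-N^3}$, and put
\[
T=r^2\ell^{-10},\qquad R=\lceil\ell^2\rceil\, r,\qquad R'=\kappa R,\qquad \kappa=\lceil K^{20}\rceil .
\]
Squares of sides $r$, $R$ and $R'$ are called cells, boxes and blocks. For every fixed $p$,
\begin{equation}\label{small}
K^p\big(\gamma R'^2+R'/L+1/r\big)\to0\qquad(\ell\to\infty).
\end{equation}
A quantity is \emph{negligible} if it is $O(R^{-p})$ for every $p$. Constants $c,C$ depend only on $\lambda,g,w,\beta$, and $\ell$ is always large.

\subsection{Loop estimates and the approximate corrector}\label{loops}

We work on $\mathbb Z^2$ in this subsection. An element $F$ of the $n$th Wiener chaos has a symmetric kernel $\hat f(k_1,\dots,k_n)$, with $k_j\in[-\pi,\pi]^2$ and $\|F\|^2=n!\int|\hat f|^2\prod_j\dd^2k_j/(2\pi)^2$. Put
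\[
\omega_i(k)=4\sin^2(k\cdot\be_i/2),\qquad \Omega_i=\sum_j\omega_i(k_j),\qquad \Omega=\Omega_1+\Omega_2 .
\]
Then $-S=\lambda\Omega_1+\Omega_2$. A quadratic vector field with centred coefficients changes the degree by $+1$, $-1$ or $-3$. Antisymmetry thus gives $A=A_+-A_+^*$, where $A_+F$ has kernel
\begin{equation}\label{Aplus}
\frac2{n+1}\sum_{i<j}\hat v(k_i,k_j)\hat f(k_i+k_j,\dots),\qquad
|\hat v(p,p')|^2=\frac{g^2}4\,\omega_1(p+p')\,|\hat w(p,p')|^2 .
\end{equation}
The dots stand for the remaining momenta. The symbol $\hat w$ of $w$ is smooth, and $\hat w(0,0)=1$. For a symmetric multiplier $\cM$ on chaos $n+1$, define a multiplier on chaos $n$ by
\[
\Sigma_j[\cM]=\frac{g^2}2\int\frac{\dd^2p}{(2\pi)^2}\,|\hat w(p,k_j-p)|^2\,\cM(p,k_j-p,\dots).
\]

\begin{lemma}\label{off}
If $0\le\cM\le C/\Omega$ and $F$ is in chaos $n$, then
\[
\Big|\langle A_+F,\cM A_+F\rangle-\Big\langle F,\sum_j\omega_1(k_j)\Sigma_j[\cM]F\Big\rangle\Big|\le Cn^2\langle F,\Omega_1F\rangle .
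\]
\end{lemma}

\begin{proof}
Let $h_{ij}$ be the summand in \eqref{Aplus}, and expand the square. Equal pairs give the term with $\Sigma_j$. For distinct pairs, label them so that $i\notin\{i',j'\}$ and $i'\notin\{i,j\}$. Then
\[
2\cM|h_{ij}h_{i'j'}|\le\frac C{|k_i|^2+|k_{i'}|^2}\Big(\frac{|k_{i'}|}{|k_i|}|h_{ij}|^2+\frac{|k_i|}{|k_{i'}|}|h_{i'j'}|^2\Big).
\]
In the first term bound $\hat w$ by a constant and integrate over $k_i$ at fixed $k_i+k_j$, using
\[
\int_{\mathbb R^2}\frac{a\,\dd^2k}{|k|(|k|^2+a^2)}=\pi^2 .
\]
The second term is symmetric. Each of the at most $\binom{n+1}2^2$ choices thus contributes at most $C\,(n+1)!\,(n+1)^{-2}\int\omega_1(k_1)|\hat f|^2\le Cn^{-2}\langle F,\Omega_1F\rangle$.
\end{proof}

We introduce a running diffusivity and the corresponding propagator,
\[
\tilde\lambda(t)=\big[N^9+c_0\ln(1+t)\big]^{2/3},\quad
\tau=\frac1{T^{-1}+\Omega},\quad \Lambda=\tilde\lambda(\tau),\quad
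\cR=\frac1{T^{-1}+\Lambda\Omega_1+\Omega_2}.
\]
Thus $N^6\le\Lambda\le C\ell^{2/3}$, and
\begin{equation}\label{flow}
(1+t)\frac{\dd\tilde\lambda}{\dd t}=\frac{g^2}{16\pi\sqrt{\tilde\lambda}} .
\end{equation}
The large initial value $N^6$ serves to dominate the error in Lemma \ref{off}.

\begin{lemma}\label{diag}
Uniformly in $n\ge1$, in $j$ and in the momenta,
\begin{gather*}
\Sigma_j[\cR]=\Lambda+O(N^6),\qquad
\Sigma_j[\Lambda^\beta\Omega_1\cR^2]\le\Big(\frac1{2\beta}+o(1)\Big)\Lambda^\beta,\\
\Sigma_j\Big[\frac{T^{-1}\cR}{r^{-2}+\Omega}\Big]\le CN,\qquad
\Sigma_j\Big[\frac1{r^{-2}+\Omega}\Big]\le C\ell .
\end{gather*}
\end{lemma}

\begin{proof}
Primes denote values at the $n+1$ momenta under the integral. We have $1/\tau'\asymp1/\tau+|p|^2$. The last two integrands are at most $C[(1+T|p|^2)(r^{-2}+|p|^2)]^{-1}$ and $C(r^{-2}+|p|^2)^{-1}$, which gives the second line.

The first two integrands are at most $C\tau'$. The region outside the window $\ell^2\tau^{-1/2}\le|p|\le\ell^{-2}$ therefore contributes $O(\ln\ell)$. If the window is empty, then $\Lambda=N^6+O(\ln\ell)$ and we are done.

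Inside the window, put $t=|p|^{-2}$ and $\tilde\lambda=\tilde\lambda(t)$. Then $\Lambda'=\tilde\lambda+O(1)$, $\Omega_i'=2p_i^2+O(\ell^{-2}|p|^2)$ and $|\hat w|^2=1+O(\ell^{-2})$. Hence
\[
|\hat w|^2\cR'=\frac{1+O(1/\tilde\lambda)}{2(\tilde\lambda p_1^2+p_2^2)} .
\]
The angular integrals are
\[
\int_0^{2\pi}\frac{\dd\vartheta}{\tilde\lambda\cos^2\vartheta+\sin^2\vartheta}=\frac{2\pi}{\tilde\lambda^{1/2}},\qquad
\int_0^{2\pi}\frac{\cos^2\vartheta\,\dd\vartheta}{(\tilde\lambda\cos^2\vartheta+\sin^2\vartheta)^2}=\frac{\pi}{\tilde\lambda^{3/2}} .
\]
By \eqref{flow}, the window contributes $\int(1+O(1/\tilde\lambda))\,\dd\tilde\lambda=\Lambda-N^6+O(\ln\ell)$ to the first quantity. It contributes $(\frac12+o(1))\int\tilde\lambda^{\beta-1}\dd\tilde\lambda+O(1)$ to the second. Since $\ln\ell=o(\Lambda^\beta)$, the first line follows.
\end{proof}

For a cell $\Delta$ let $W_\Delta=\sum_{x\in\Delta}\wick{w_x}$, where $\wick{w_x}=w_x-\nu(w_x)$. Define
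\[
U_2=(1-T^{-1}\cR)\cR W_\Delta,\qquad U_{n+1}=\cR A_+U_n,\qquad U_\Delta=\sum_{n=2}^NU_n .
\]
The kernel of every $U_n$ vanishes when all its momenta are zero.

\begin{lemma}\label{resid}
Let $y$ be the part of $W_\Delta+\cL U_\Delta$ of degree at least $2$. Then
\[
\|y\|_-^2:=\langle y,(r^{-2}-S)^{-1}y\rangle\le CN^{12}\ell^{2\beta/3}r^2 .
\]
Let $V_\Delta$ be obtained by restricting the position space kernels of $U_\Delta$ to the concentric square $2\Delta$ of side $2r$. Then $U_\Delta-V_\Delta$ is negligible in $L^2(\nu)$, and the sums of the absolute values of its kernels are negligible.
\end{lemma}

\begin{proof}
Put $a_n=\langle U_n,\Lambda^\beta\Omega_1U_n\rangle$. For any multiplier,
\begin{equation}\label{source}
\langle W_\Delta,\cM W_\Delta\rangle=\frac4{g^2}\int\frac{\dd^2k}{(2\pi)^2}\,|\hat1_\Delta(k)|^2\,\Sigma_1[\cM](k).
\end{equation}
So $a_2\le C\ell^{2\beta/3}r^2$. Since $N^2=o(\Lambda^\beta)$, Lemmas \ref{off} and \ref{diag} give $a_{n+1}\le(\frac1{2\beta}+o(1))a_n$ for $n<N$. Thus $\sum_na_n\le C\ell^{2\beta/3}r^2$ and $\ell^2a_N\le r^2$.

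We have $S\cR=-1+[T^{-1}+(\Lambda-\lambda)\Omega_1]\cR$. Hence $y_{N+1}=A_+U_N$, and for $2\le n\le N$,
\[
y_n=\big[(\Lambda-\lambda)\Omega_1-1_{n<N}A_+^*\cR A_+\big]U_n+T^{-1}U_n+1_{n=2}\,T^{-1}\cR W_\Delta .
\]
We estimate the contributions to $\|y\|_-^2$ with the two lemmas.
\begin{itemize}
\item For $n<N$ the bracket is a symmetric operator lying between $\pm CN^6\Omega_1$. It contributes at most $CN^{12}a_n$.
\item The terms with $T^{-1}$ contribute at most $CN^2a_{n-1}$ for $n\ge3$, and $CNr^2$ for $n=2$.
\item The bracket for $n=N$, and $y_{N+1}$, contribute at most $C\ell^2a_N$.
\end{itemize}
Summing proves the first claim.

For the second, centre $\Delta$ at the origin. Give the kernels the weight $\ee^{z\cdot x_1}$ in their first argument, where $z=\pm\be_i/(\ell\sqrt T)$. This shifts $k_1$ by $\mathrm iz$, and changes each $\Omega_i$ by $O(\ell^{-1}(T^{-1}+\Omega_i))$. Consequently $\tau$, $\Lambda$ and $\cR$ are analytic in this strip and change by factors $1+o(1)$.

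In the weighted square norm of kernels, $\cR$ thus has norm at most $2T$. The operator $A_+$ has finite range, and norm at most $Cn$. So the weighted norm of $U_n$ is at most $\ee^{CN\ell+|z|r/2}$. Outside $2\Delta$ one of the weights is at least $c\,\ee^{|z|r}$ and keeps growing exponentially. As the kernels are symmetric and $|z|r=\ell^4\gg N\ell$, both tails are negligible.
\end{proof}

\subsection{Restriction to a box}

Divide a box $B$ into cells and discard those touching its boundary. Let $\chi$ be the indicator of the remaining cells, and $\bar\chi=1-O(\ell^{-2})$ their volume fraction. Summing over these cells, put
\[
W=\sum_\Delta W_\Delta,\qquad V=\sum_\Delta V_\Delta,\qquad \theta_x=\langle\wick{w_x},V\rangle .
\]
The polynomial $V$ depends only on the inner square $B^\circ=\bigcup2\Delta$, which is surrounded by a margin of width $r/2$. The kernels of $U_\Delta$ sum to zero. By Lemma \ref{resid}, the conditional expectation $\nu(V|m_{B^\circ})$ is therefore negligible, and so is $\nu(V|m_B)$.

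\begin{lemma}\label{box}
We have
\begin{equation}\label{fd}
W+\cL V=\bar\chi\,(m_B^2-1)+\frac g2\sum_x\theta_x\nabla_1\phi_x+Y,
\end{equation}
where
\[
\|Y\|_{-1,B}^2\le\delta^2GR^2,\qquad\sum_{x\in B}(\theta_x-G)^2\le\delta^2GR^2,\qquad\cE(V)\le(1+C\delta)GR^2 .
\]
\end{lemma}

\begin{proof}
By antisymmetry of $A$, the second term on the right of \eqref{fd} is the part of $\cL V$ of degree one. As in \eqref{source}, up to a negligible error,
\[
\hat\theta(k)=\frac4{g^2}\,\hat\chi(k)\,\Sigma_1[\cR-T^{-1}\cR^2](k).
\]
By Lemma \ref{diag}, the factor multiplying $\hat\chi$ is $G+O(N^6)$ for $|k|\le T^{-1/2}$, and is $O(G)$ everywhere. The region $|k|>T^{-1/2}$ carries at most $CR\sqrt T$ of $\int|\hat\chi|^2$. Including the discarded cells, we get $\sum_B(\theta_x-G)^2\le CN^{12}R^2$, which implies the second bound.

Let $y_\Delta$ be the part of $W_\Delta+\cL V_\Delta$ of degree at least $2$. By (F3) and \eqref{hyp}, its conditional expectation given $m_{3\Delta}$ is $(m_{3\Delta}^2-1)/9$. Subtract this, and call the result $Y_\Delta$.

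Choose a cutoff $0\le\zeta\le1$ with $|\nabla\zeta|\le C/r$. It is to equal $1$ on the sites entering $y_\Delta$, and to vanish near the boundary of $3\Delta$ and beyond. To compute $\|Y_\Delta\|_{-1,3\Delta}$ it suffices to use test functions $h$ of degree at most $N+1$, orthogonal to the functions of $m_{3\Delta}$. Multiplying their kernels by $\prod_j\zeta(x_j)$ produces $h^\zeta$ with $\langle Y_\Delta,h\rangle=\langle y_\Delta,h^\zeta\rangle$. By (F1),
\[
\cE(h^\zeta)+r^{-2}\|h^\zeta\|^2\le2\cE_{3\Delta}(h)+CNr^{-2}\|h\|^2\le CN\cE_{3\Delta}(h).
\]
So $\|Y_\Delta\|_{-1,3\Delta}^2\le CN\|y_\Delta\|_-^2$. Each bond belongs to at most nine squares $3\Delta$, whence
\[
\Big\|\sum_\Delta Y_\Delta\Big\|_{-1,B}^2\le CN^{13}\ell^{2\beta/3}R^2 .
\]

The rest of $Y$ is $\frac19\sum_\Delta(m_{3\Delta}^2-1)$ minus its conditional expectation $\bar\chi(m_B^2-1)$. The matrix $M$ of the first quadratic form satisfies $0\le M\le1$ and $\mathrm{tr}\,M\le(R/r)^2$. The $a$th Neumann eigenvalue of $B$ is at least $ca/R^2$. In the Neumann eigenbasis, the squared norm of this rest is thus at most
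\[
CR^2\sum_{a\ge1}\frac{(M^2)_{aa}}a\le CR^2\ln(R/r).
\]
This proves the first bound.

Finally, pairing \eqref{fd} with $V$ gives $\cE(V)=\sum_x\chi_x\theta_x-\langle V,Y\rangle$ up to a negligible term. The third bound now follows from the first two.
\end{proof}

Let $V^{\rm e}$ and $V^{\rm o}$ be the even and odd parts of $V$ under $\phi\to-\phi$, and likewise for $Y$. The operator $S$ preserves parity and $A$ reverses it. So $\cE(V)=\cE(V^{\rm e})+\cE(V^{\rm o})$, and \eqref{fd} splits into
\begin{align}
W-\bar\chi(m_B^2-1)+AV^{\rm o}&=-SV^{\rm e}+Y^{\rm e},\label{even}\\
(S-A)V^{\rm e}&=SV-\frac g2\sum_x\theta_x\nabla_1\phi_x-Y^{\rm o}.\label{odd}
\end{align}

\subsection{Removal of large fields}

Polynomials of high degree cannot be exponentiated. We replace them by bounded functions with bounded gradients.

\begin{lemma}\label{clip}
For $P=V^{\rm e}$ or $V^{\rm o}$ there is a smooth function $F$ of the field in $B^\circ$ such that, everywhere,
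\[
|F|\le KR^2,\qquad\Gamma(F)\le K^2R^2 .
\]
Moreover $F-P$ and $\p(F-P)$ are negligible in $L^4(\nu)$.
\end{lemma}

\begin{proof}
Let $S^\circ$ be the Ornstein--Uhlenbeck generator of the form $\cE$ restricted to functions of the field in $B^\circ$. Its drift is a Dirichlet Laplacian. On centred polynomials of degree at most $N$, the spectrum of $-S^\circ$ lies in $[cR^{-2},CN]$. With $P_t=-S^\circ\ee^{tS^\circ}P$ we therefore have
\[
P=2\int_0^\infty\ee^{tS^\circ}P_t\,\dd t,\qquad
\|P_t\|\le\sigma_t:=C\sqrt{N\ell}\,R\,(1+t)^{-1/2}\ee^{-ct/R^2}.
\]
Let $\Theta$ be a smooth compactly supported function with $\Theta(x)=x$ on $[-1,1]$. Put $\xi_t=\ell^{2N}\sigma_t$ and
\[
F=2\int_0^\infty\ee^{tS^\circ}\big[\xi_t\,\Theta(P_t/\xi_t)\big]\dd t .
\]
Mehler's formula gives $\Gamma(\ee^{tS^\circ}h)\le\|h\|_\infty^2/2t$ and $|\p\ee^{tS^\circ}h|\le\ee^{tS^\circ}|\p h|$ \cite{bgl}. Thus $|F|\le C\int\xi_t\,\dd t\le KR^2$ and $\Gamma(F)^{1/2}\le C\int\xi_tt^{-1/2}\dd t\le KR$.

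Hypercontractivity states that $\|P_t\|_p\le p^{N/2}\|P_t\|$ for $p\ge2$. Taking $p=\ell^2$ yields $\nu(|P_t|>\xi_t)\le\ee^{-\ell^2}$. The truncation acts only on this event, so H\"older's inequality gives the last claim.
\end{proof}

By H\"older's inequality, (F1) and (F3), both $S(F-P)$ and $A(F-P)$ are then negligible in $\|\cdot\|_{-1,B}$.

In the next two sections we place $\lfloor L/R'\rfloor^2$ disjoint blocks on the torus and divide them into boxes. They cover all but a fraction $O(R'/L)$ of the sites.

\section{Evaluation of $\mu(s)$: lower bound}

\subsection{Variational inequality}

Let $f$ be a smooth probability density with respect to $\nu_L$, bounded above and away from zero. Suppose that $(S-A)f=2\gamma\,\p^*(fu)$ for a square integrable flow $u$. Then the Donsker--Varadhan bound \cite{dv} reads
\begin{equation}\label{DV}
E\ge-\gamma\,\nu_L(f\cW)-\gamma^2\nu_L(f|u|^2).
\end{equation}
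To see this, let $\ee^{h_t(\phi)}$ be the expectation in \eqref{reduce} started from $\phi$. It obeys $\p_th=\cL h+\Gamma(h)-\gamma\cW$, and
\[
\nu_L\big(f[\cL h+\Gamma(h)]\big)=\nu_L\Big(f\Big[2\gamma\sum_bu_b\p_bh+\Gamma(h)\Big]\Big)\ge-\gamma^2\nu_L(f|u|^2).
\]
One concludes with $\ln\nu_L(\ee^{h_t})\ge\nu_L(fh_t)-\nu_L(f\ln f)$. To justify the integration by parts, first truncate $-\gamma\cW$ from above. Then $h_t$ grows at most quadratically, by Jensen's inequality, and a cutoff in $\sum\phi_x^2$ can be inserted and removed.

\subsection{Trial state}

Apply Lemma \ref{clip} to $V^{\rm e}$, subtract the conditional expectation given $m_{B^\circ}$, and call the result $F_B$. The subtracted term and its gradient are negligible in $L^4$, and $|F_B|\le2KR^2$. We choose
\[
f=\prod_Bf_B,\qquad f_B=1-2\gamma F_B .
\]
By \eqref{small}, $|f_B-1|\le1/K$.

Condition $\nu_L$ on all the $m_{B^\circ}$ and on the field outside the inner squares. The inner squares are then independent, and each $f_B$ has mean one. So $f$ is a probability density. The marginal of $f\nu_L$ in $B$ is $f_B\,\varrho(m_B)\,\nu$, where $\varrho$ is the density of a centred Gaussian of variance $1-R^2/L^2$ with respect to the standard one. It satisfies
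\[
\varrho\le1+R^2/L^2,\qquad|\varrho-1|\le C(1+m_B^2)R^2/L^2 .
\]

\emph{Gain.} Each $w_x$ involves at most one inner square. If $W_B$ is the sum of the $\wick{w_x}$ supported in $B$, then
\[
-\gamma\,\nu_L(f\cW)=2\gamma^2\sum_B\nu(\varrho F_BW_B).
\]
Since $\|W_B\|\le CR$, replacing $\varrho$ by $1$ changes each summand by at most $CR\,\|F_B\|_4\,R^2/L^2$. This crude estimate loses a factor $R$, so we use the dual norm instead. Inequality \eqref{Wbound} below, applied to $W_B$ on each fibre $m_B=m$, together with $\nu^m(F_B)=0$, gives
\[
|\nu((\varrho-1)F_BW_B)|\le C\sqrt\ell\,R\;\cE(F_B)^{1/2}R^2/L^2\le R^2 .
\]
Also $\nu(F_BW_B)=\sum_x\theta_x$ up to a negligible error. Lemma \ref{box} yields
\begin{equation}\label{gain}
-\gamma\,\nu_L(f\cW)\ge2\gamma^2L^2G(1-C\delta).
\end{equation}

\emph{Cost.} By \eqref{odd}, $(S-A)F_B=-\p^*J_B$ for a flow in $B$ of the form
\[
J_B=(\lambda_b\p_bV)_b+\frac g2\,\theta\,\be_1+J',\qquad\|J'\|^2\le2\delta^2GR^2 .
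\]
The middle term has squared norm of order $G^2R^2$, which is too large. However, it is almost the same on all longitudinal bonds, and a uniform flow moves no mass: $\p^*(f\be_1)=0$ on the torus. No bond touches two inner squares, so we may use in \eqref{DV}
\[
u=\sum_B\frac{J_B}{f_B}-\frac g2\,G\,\be_1 .
\]
On the bonds of $B$, Lemma \ref{box} gives $\|J_B-\frac g2G\be_1\|^2\le(1+C\delta)GR^2$. The factors $f_B$ and $\varrho$ change this norm by at most $CGR/K$. The bonds lying in no box contribute at most $CG^2L^2(R'/L+1/R)$. Hence $\nu_L(f|u|^2)\le(1+C\delta)GL^2$. With \eqref{DV} and \eqref{gain},
\[
E\ge\gamma^2L^2G(1-C\delta).
\]

\section{Evaluation of $\mu(s)$: upper bound}

\subsection{Reduction to a symmetric problem}

For a bounded smooth function $\Phi$, integration by parts gives
\[
\nu_L\big(\psi\,\ee^{-\Phi}\cL(\ee^{\Phi}\psi)\big)=\nu_L\big(-\Gamma(\psi)+\psi^2[A\Phi+\Gamma(\Phi)]\big).
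\]
The energy estimate for the Feynman--Kac equation, conjugated by $\ee^\Phi$, therefore yields
\begin{equation}\label{ray}
E\le\sup_{\nu_L(\psi^2)=1}\nu_L\big(-\Gamma(\psi)+\psi^2[A\Phi+\Gamma(\Phi)-\gamma\cW]\big).
\end{equation}
(One first kills the process outside a ball, and then lets the ball grow.)

From now on $F_B$ is the function that Lemma \ref{clip} associates with $V^{\rm o}$. Let $\gamma'=\gamma(1+O(\ell^{-2}))$ be $\gamma$ divided by the fraction of the torus covered by the retained cells. Write $\mathrm{av}$ for the average over all translations of the family of boxes, and take $\Phi=-\gamma'\,\mathrm{av}\sum_BF_B$. By convexity of $\Gamma$, the square bracket in \eqref{ray} is at most
\begin{equation}\label{pot}
\mathrm{av}\sum_B\Big[-\gamma'Z_B+\gamma'^2\Gamma(F_B)-\gamma'\bar\chi\big(m_B^2-\nu_L(m_B^2)\big)\Big],
\end{equation}
where $Z_B=W-\bar\chi(m_B^2-1)+AF_B$. By (F3), $\nu^m(Z_B)=0$ for all $m$. By \eqref{even} and Lemma \ref{box},
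\begin{equation}\label{second}
\|Z_B\|_{-1,B}^2+\cE(F_B)\le(1+C\delta)GR^2 .
\end{equation}

We split $\Gamma(\psi)$ into fractions $1-2\delta$, $\delta$ and $\delta$. They will be used in the boxes, in the blocks, and on the whole torus respectively.

\subsection{Control of the nonlinearity}

Estimate \eqref{second} holds in the stationary state, whereas $\psi$ in \eqref{ray} is arbitrary. The next lemma bridges this gap. It rests on a stream function for $A$ whose typical size is only a power of $\ell$.

\begin{lemma}\label{form}
There is a function $H(\phi^\perp)\ge1$, with mean at most $C\sqrt\ell$ and Lipschitz constant at most $C$, such that for all $m$ and $h$,
\[
|\nu^m(Z_Bh)|\le K^2\,\nu^m\Big[(H+|m|)\big(R\,\Gamma_B(h)^{1/2}+H|h|\big)\Big].
\]
\end{lemma}

\begin{proof}
\emph{The term $W$.} Its matrix $M$ has bounded norm. Let $\mathsf P$ project on fields of zero sum in $B$, and let $\mathsf K$ be the positive Neumann Laplacian with conductances $\lambda_b$. Gaussian integration by parts gives
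\[
\nu^m\big([W-\nu^m(W)]h\big)=\nu^m\big[\mathsf P\p h\cdot M(\phi^\perp+2m/R)\big].
\]
Set $H_1=R^{-1}|\mathsf K^{-1/2}\mathsf PM\phi^\perp|$. Then
\begin{equation}\label{Wbound}
\big|\nu^m\big([W-\nu^m(W)]h\big)\big|\le R\,\nu^m\big[(H_1+C|m|)\,\Gamma_B(h)^{1/2}\big].
\end{equation}
The function $H_1$ has bounded Lipschitz constant. Its mean is at most $C\sqrt\ell$, because $\mathrm{tr}\,\mathsf K^{-1}\mathsf P\le CR^2\ell$. The argument applies to any quadratic form with bounded matrix.

\emph{The term $AF$, where $F=F_B$.} For integer $\rho$ let $I_\rho$ be the convolution with the uniform distribution on $\{0,\dots,\rho-1\}^2$. Interpolate linearly for $1\le\rho\le r/8$, and let a dot denote $\dd/\dd\rho$. Two consecutive distributions can be coupled at distance at most $2$. Hence $\|\dot I_\rho u\|_2\le C\|\nabla u\|_2$, where $\|\cdot\|_2$ is the Euclidean norm of a lattice field.

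Put $A_\rho F=v(I_\rho\phi,I_\rho\phi;I_\rho\p F)$, so that $A_1=A$. Because of the margin around $B^\circ$, only sites of $B$ enter the following formulae. Define
\[
\cH_\phi(u,u')=2v(I_\rho\phi,\dot I_\rho u;I_\rho u')-2v(I_\rho\phi,\dot I_\rho u';I_\rho u).
\]
This form is antisymmetric in $u,u'$, and vanishes when $u$ is constant. Identity \eqref{cyclic} gives
\[
\dot A_\rho F=\cH_\phi(\phi,\p F).
\]

Now integrate by parts, under $\nu^m$, the factor $\phi$ in the first argument. The term with the Hessian of $F$ vanishes by antisymmetry. By \eqref{cyclic}, the term in which the subscript $\phi$ is differentiated equals
\[
\sum_x\big[2v(I_\rho\delta_x,\dot I_\rho\delta_x;I_\rho\p F)+v(I_\rho\delta_x,I_\rho\delta_x;\dot I_\rho\p F)\big].
\]
By translation invariance, each part is a constant times the sum of a lattice gradient. So this term vanishes as well, and
\[
\nu^m(h\dot A_\rho F)=\nu^m\big(\cH_\phi(\p h,\p F)\big).
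\]

Let $H_0$ be the maximum, over all squares in $B$, of the side times the modulus of the average of $\phi^\perp$. It is $1$-Lipschitz, with mean at most $C\sqrt\ell$. We have $|I_\rho\phi|\le CH_0/\rho+|m|/R$, and therefore
\[
|\cH_\phi(\p h,\p F)|\le C\big(H_0/\rho+|m|/R\big)\,\Gamma_B(h)^{1/2}\,\Gamma(F)^{1/2}.
\]
The integral of this over $\rho$ is at most $CKR(\ell H_0+|m|)\Gamma_B(h)^{1/2}$. At the endpoint we use $v(1,1;\cdot)=0$ and get
\[
|A_{r/8}F|\le C\,\frac{H_0}r\Big(\frac{H_0}r+\frac{|m|}R\Big)R\,\Gamma(F)^{1/2}\le CK\ell^4H_0(H_0+|m|).
\]
The lemma follows with $H=1+H_0+H_1$.
\end{proof}

\subsection{A single box}

Conditionally on $m_B=m$ and on the field outside $B$, the measure $\nu_L$ is $\nu^m$. For $\nu^m(\psi^2)=1$ consider
\[
\mathcal Q=\nu^m\big(-(1-2\delta)\Gamma_B(\psi)+\psi^2[-\gamma'Z_B+\gamma'^2\Gamma(F_B)]\big).
\]
Write $\psi=\nu^m(\psi)+\psi'$ and $X^2=R^2\nu^m(\Gamma_B(\psi))$. By (F1), $\nu^m(\psi'^2)\le\min(1,CX^2)$. Let $z_m$ be the dual norm of $Z_B$ on this fibre, so that the Gaussian average of $z_m^2$ is $\|Z_B\|_{-1,B}^2$.

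Apply Lemma \ref{form} and (F2), first with $h=\psi'$ and then with $h=\psi'^2$. This gives $z_m\le K^3R(1+|m|)$ and
\[
|\nu^m(Z_B\psi^2)|\le2z_mX/R+K^3\big(X^2+|m|X\min(1,X)\big).
\]
The pointwise bound on $\Gamma(F_B)$ gives
\[
\nu^m(\Gamma(F_B)\psi^2)\le(1+\delta)\,\nu^m(\Gamma(F_B))+K^3R^2X^2 .
\]

Suppose that $|m|\le\ell$. By \eqref{small}, the terms containing $K$ contribute at most $\delta X^2/R^2$ to $\mathcal Q$. Maximising over $X$, we find
\[
\mathcal Q\le(1+C\delta)\gamma^2\big[z_m^2+\nu^m(\Gamma(F_B))\big].
\]
For $|m|>\ell$ we use $\min(1,X)\le1$ and find $\mathcal Q\le\gamma^2R^2K^7m^2$. This range has negligible Gaussian weight. With \eqref{second}, we obtain $\mathcal Q\le\gamma^2R^2\epsilon(m)$ for a function $\epsilon$ satisfying
\begin{equation}\label{eps}
0\le\epsilon(m)\le K^7(1+m^2),\qquad\nu(\epsilon(m_B))\le(1+C\delta)G .
\end{equation}

\subsection{Fluctuations of the box densities}

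Next we replace $\epsilon(m_B)$ by its mean. Fix a block $B'$ and the value $m'=m_{B'}$. Under $\nu^{m'}$, the variable $m_B$ of a box $B\subset B'$ is Gaussian, with mean $m'/\kappa$ and variance $1-\kappa^{-2}$. Comparing this law with the standard one, \eqref{eps} gives
\[
\nu^{m'}(\epsilon(m_B))\le(1+C\delta)G+CK^7\kappa^{-1}(1+m'^2).
\]
Decompose a normalised $\psi$ as before, now on the block. By (F1) and (F2),
\[
\nu^{m'}\big(\epsilon(m_B)\psi'^2\big)\le CK^7\big[R'^2\nu^{m'}(\Gamma_{B'}(\psi))+m'^2/\kappa^2\big].
\]
We use $\psi^2\le1+\delta+2\psi'^2/\delta$ and sum over the $\kappa^2$ boxes. Since $K^8\gamma^2R'^4\le\delta$ by \eqref{small},
\begin{equation}\label{block}
\nu^{m'}\Big(-\delta\,\Gamma_{B'}(\psi)+\psi^2\gamma^2R^2\sum_{B\subset B'}\epsilon(m_B)\Big)\le\gamma^2R'^2\big[(1+C\delta)G+m'^2\big].
\end{equation}

Let $\Pi$ and $\Pi'$ be the orthogonal projections on the spans of the indicators of the boxes and of the blocks. Set $M=\gamma'\bar\chi\,\Pi-\gamma^2R'^2\,\Pi'$. Since $\Pi'\le\Pi$,
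\[
0\le M\le2\gamma,\qquad\mathrm{tr}\,M\le2\gamma L^2/R^2 .
\]
The quadratic terms of \eqref{pot} and \eqref{block} add up to $\nu_L(\phi\cdot M\phi)-\phi\cdot M\phi$, plus a constant at most $\gamma^2L^2$.

The matrix $\mathrm{av}\,M$ is diagonal in the real Fourier basis, and its eigenvalues $M_k$ obey the same bounds. The modes $\phi_k$ with $k\ne0$ are independent standard Gaussians under $\nu_L$. Hence
\begin{equation}\label{last}
E\le(1+C\delta)\gamma^2L^2G+\sup_\psi\Big\{\sum_{k\ne0}M_k\big[1-\nu_L(\phi_k^2\psi^2)\big]-\delta\,\nu_L(\Gamma(\psi))\Big\}.
\end{equation}

Put $d_k^2=\nu_L[(\p\psi/\p\phi_k)^2]$, so that $\nu_L(\Gamma(\psi))\ge c\sum_k|k|^2d_k^2$. Integration by parts gives $1-\nu_L(\phi_k^2\psi^2)=-2\nu_L(\phi_k\psi\,\p\psi/\p\phi_k)$. When this quantity is positive, $\nu_L(\phi_k^2\psi^2)<1$. It is therefore always at most $\min(1,2d_k)$. The supremum in \eqref{last} is thus at most
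\[
2\gamma\,\#\{k:0<|k|^2\le\gamma\}+\frac C\delta\sum_{|k|^2>\gamma}\frac{M_k^2}{|k|^2}.
\]
The first term is at most $C\gamma^2L^2$. In the sum, the trace bound shows that the modes $|k|>1/R$ contribute at most $C\gamma^2L^2$. The other modes satisfy $c\,\ee^{-\ell}\le|k|^2\le R^{-2}$, and contribute at most $C\gamma^2L^2N^3$. Since $N^3/\delta\le\delta G$, we arrive at
\[
E\le\gamma^2L^2G(1+C\delta).
\]
Together with section 3, this proves \eqref{goal} and Theorem \ref{main}.\qed

\section{Scaling behaviour of the current distribution}

\subsection{Enhanced currents}

We prove Corollary \ref{cor}. Let $s_q=-q/(2\cA\ell_q^{2/3})$. For $s=as_q$ with $1\le a\le2$ we have $\ell=\ell_q+O(\ln\ell_q)$. Theorem \ref{main} then gives
\[
L^{-2}\mu(as_q)+\bar\jmath\,as_q=\big(a^2+o(1)\big)\frac{q^2}{4\cA\ell_q^{2/3}} .
\]
The exponential Chebyshev inequality with $a=1$ yields the upper bound.

For the lower bound, fix a small $\varepsilon>0$ and tilt the law of the histories by $\ee^{-(1+2\varepsilon)s_qQ}$. Apply the same inequality under the tilted law, using the values $a=1+\varepsilon$ and $a=1+3\varepsilon$. For large $\ell_q$, it shows that $Q/(L^2t)-\bar\jmath$ lies in $[q,(1+4\varepsilon)q]$ with tilted probability tending to one as $t\to\infty$. Removing the tilt on this event gives the lower bound up to a factor $1+O(\varepsilon)$ in the exponent. We then let $\varepsilon\to0$.\qed

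\subsection{Reduced currents}

No estimate like \eqref{result} can hold for $s>0$. For the discretisation \eqref{example},
\[
\sum_xw_x=\sum_k\tfrac13\big(2+\cos(k\cdot\be_1)\big)\phi_k^2\ge\phi_{k_0}^2,\qquad k_0=(0,2\pi/L).
\]
The nonlinearity does not act on the transverse mode $\phi_{k_0}$. With $D=1$, this mode is an Ornstein--Uhlenbeck process of rate $\omega=4\sin^2(\pi/L)$. The expectation of $\exp(\frac{sg}2\int_0^t\phi_{k_0}^2\,\dd t')$, as a function of the initial value, is proportional to $\ee^{a(t)\phi_{k_0}^2}$, where $\dot a=\omega(4a^2-2a)+sg/2$. The solution blows up in finite time when $sg/2>\omega/4$. Hence
\[
\mu(s)=+\infty\qquad\text{for}\quad sg>2\sin^2(\pi/L).
\]
This instability is the counterpart of the phase separation known for lattice gases at reduced current \cite{bd2,jts}. Here the quadratic current does not saturate it.

\section{Conclusions}

We have obtained the leading singularity of the dynamical free energy of a two-dimensional driven diffusive system at fixed drive, with its amplitude and uniformly in the system size. The result justifies the matching rule used in \cite{ltw}: to leading order, the coefficient of $s^2$ is the running longitudinal diffusivity at the time scale $1/|s|$. It also shows that this scale is replaced by $L^2$ when the latter is shorter.

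The proof uses the Gaussian stationary measure throughout. It therefore does not cover the exclusion process, nor noise that violates the Einstein relation. For the exclusion process, the comparison of generators in \cite{moulard} may supply an analogue of Lemma \ref{box}, but Lemmas \ref{clip} and \ref{form} would need new proofs. The other two systems considered in \cite{ltw} are not treated here.

\begin{thebibliography}{99}

\bibitem{bd1} Bodineau T and Derrida B, {\it Phys. Rev. Lett.} {\bf 92} 180601 (2004)

\bibitem{bertini} Bertini L, De Sole A, Gabrielli D, Jona-Lasinio G, and Landim C, {\it Phys. Rev. Lett.} {\bf 94} 030601 (2005)

\bibitem{dl} Derrida B and Lebowitz J L, {\it Phys. Rev. Lett.} {\bf 80} 209 (1998)

\bibitem{da} Derrida B and Appert C, {\it J. Stat. Phys.} {\bf 94} 1 (1999)

\bibitem{ltw} Lecomte V, T\"auber U C, and van Wijland F, {\it Current distribution in systems with anomalous diffusion: renormalisation group approach}, {\it J. Phys. A} {\bf 40} 1447 (2007), e-print {\tt cond-mat/0611265}

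\bibitem{js} Janssen H K and Schmittmann B, {\it Z. Phys. B} {\bf 63} 517 (1986)

\bibitem{bks} van Beijeren H, Kutner R, and Spohn H, {\it Phys. Rev. Lett.} {\bf 54} 2026 (1985)

\bibitem{krug} Krug J, Neiss R A, Schadschneider A, and Schmidt J, {\it Logarithmic superdiffusion in two dimensional driven lattice gases}, e-print {\tt arXiv:1711.03728}

\bibitem{yau} Yau H-T, {\it Ann. Math.} {\bf 159} 377 (2004)

\bibitem{lqsy} Landim C, Quastel J, Salmhofer M, and Yau H-T, {\it Commun. Math. Phys.} {\bf 244} 455 (2004)

\bibitem{dghs} De Gaspari D and Haunschmid-Sibitz L, {\it $(\log t)^{2/3}$-superdiffusivity for the 2d stochastic Burgers equation}, e-print {\tt arXiv:2404.07728}

\bibitem{cmt} Cannizzaro G, Moulard Q, and Toninelli F, {\it Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension}, e-print {\tt arXiv:2501.00344}

\bibitem{ckm} Cannizzaro G, Klose T, and Moulard Q, {\it Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension}, e-print {\tt arXiv:2601.05945}

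\bibitem{moulard} Moulard Q, {\it Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process}, e-print {\tt arXiv:2610.18847}

\bibitem{cgt} Cannizzaro G, Gubinelli M, and Toninelli F, {\it Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$}, e-print {\tt arXiv:2304.05730}

\bibitem{ly} Lieb E H and Yngvason J, {\it Phys. Rev. Lett.} {\bf 80} 2504 (1998)

\bibitem{kl} Kipnis C and Landim C, {\it Scaling Limits of Interacting Particle Systems} (Berlin: Springer, 1999)

\bibitem{fp} Fannjiang A and Papanicolaou G, {\it SIAM J. Appl. Math.} {\bf 54} 333 (1994)

\bibitem{ss} Sasamoto T and Spohn H, {\it J. Stat. Phys.} {\bf 137} 917 (2009)

\bibitem{bgl} Bakry D, Gentil I, and Ledoux M, {\it Analysis and Geometry of Markov Diffusion Operators} (Cham: Springer, 2014)

\bibitem{dv} Donsker M D and Varadhan S R S, {\it Proc. Natl. Acad. Sci. USA} {\bf 72} 780 (1975)

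\bibitem{bd2} Bodineau T and Derrida B, {\it Phys. Rev. E} {\bf 72} 066110 (2005)

\bibitem{jts} Jack R L, Thompson I R, and Sollich P, {\it Phys. Rev. Lett.} {\bf 114} 060601 (2015)

\end{thebibliography}
\end{document}
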